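\documentclass[conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\one{\mathbf{1}}
\def\Pts{\mathcal{P}}
\def\T{\mathcal{T}}
\def\En{\mathcal{E}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\bias}{bias}

\begin{document}

\title{One-Way Quantum Advantage Beyond the Square Root of the Input Length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many classical bits are needed to replace one short quantum message in computing a partial Boolean function. For inputs of $n$ bits and messages of $O(\log n)$ qubits, Boolean Hidden Matching shows that $\Omega(\sqrt n)$ bits may be necessary. Aaronson asked in 2004 whether $O(\sqrt n)$ bits always suffice. We show that they do not. An explicit function built from the binary code of a projective plane has a one-way protocol with $O(\log n)$ qubits, while its randomized one-way complexity is $\Theta(n^{\log_3 2})$, where $\log_3 2\approx 0.63$. A variant with a message of $O(\log^2 n)$ qubits needs $\Omega(n^{\log_3 2})$ bits even when classical interaction is unrestricted.
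\end{abstract}

\section{Introduction}

The comparison of quantum and classical messages underlies results on streaming and bounded-storage cryptography~\cite{gkkrw}, quantum advice~\cite{aaronson}, and experimental tests of quantum memory~\cite{kretschmer}. Its standard setting is one-way communication. Alice and Bob each hold $n$ bits, Alice sends one message, and Bob must output the value of a partial Boolean function $f$, with error at most $1/3$ on every input where $f$ is defined. We write $Q^1(f)$ for the number of qubits needed without prior entanglement and $R^1(f)$ for the number of bits needed with public coins. We write $R(f)$ for the number of bits needed when the players may also interact.

This paper concerns the largest possible value of $R^1(f)$ when $Q^1(f)=O(\log n)$. Boolean Hidden Matching attains $\Theta(\sqrt n)$~\cite{bjk,gkkrw}. One quantum message can also outperform classical interaction~\cite{kr}, and here the largest known lower bound is $R(f)=\Omega(\sqrt n)$, with $Q^1(f)=O(\log^2n)$~\cite{shape}. Exponents above $1/2$ have been obtained by allowing several quantum messages~\cite{bs,ssw,legall}, by replacing the function with a sampling or search problem~\cite{montanaro,adgg}, or by allowing polynomially many qubits~\cite{gkkrw,gavinsky26}. To our knowledge, no such exponent was known for a Boolean function and one message of polylogarithmic length. One obstacle is that, for Boolean functions, a quantum message of dimension $d$ can always be replaced by $O(\sqrt d)$ bits~\cite{raz,montanaro}. A larger separation therefore needs states whose dimension is much greater than the number of bits describing them.

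Our main result settles a question of Aaronson~\cite[Section~6]{aaronson}: for every partial or total $f$, does $Q^1(f)=O(\log n)$ imply $R^1(f)=O(\sqrt n)$? The answer is no. We construct explicit partial functions $f_1$ and $f_2$ with
\[
Q^1(f_1)=O(\log n),\quad R^1(f_1)=\Theta(n^{\log_32}),\qquad
Q^1(f_2)=O(\log^2 n),\quad R(f_2)=\Omega(n^{\log_32}).
\]
The two functions are modeled on Hidden Matching and on Gavinsky's shifted approximate equality~\cite{shape}, with the input strings confined to a code of low dimension. Codes of low-degree polynomials are used in a similar way in~\cite{adgg,gavinsky26}. We use the code of a projective plane.

Most of the work goes into showing that a certain sum is nearly uniform once a few points of the plane have been erased. Section~\ref{sec:setup} defines this sum. Section~\ref{sec:main} bounds its distance from uniform, by way of three lemmas whose proofs are in the Appendix. Section~\ref{sec:disc} discusses the bound. Section~\ref{sec:comm} derives the two separations, first without and then with classical interaction.

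\section{Line Parities When Points are Erased}
\label{sec:setup}

Let $q=2^s$ with $s\ge10$, and let $\Pts$ be the point set of the projective plane over $\F_q$. The plane has $N=q^2+q+1$ points and $N$ lines. We identify a subset $w\subseteq\Pts$ with its indicator in $\F_2^{\Pts}$, and we write $|w|$ for its cardinality, or weight. Let $C\subseteq\F_2^{\Pts}$ be the span of the lines. Then
\begin{equation}
\dim C\le 3^s+1. \label{dim}
\end{equation}
Indeed, the line cut out by a linear form $\lambda$ has indicator $1+\lambda^{q-1}=1+\prod_{i<s}\lambda^{2^i}$, and each factor is a combination of three fixed monomials. All the indicators thus lie in an $\F_q$-space of dimension at most $3^s+1$, and rank does not change under field extension. Equality holds in (\ref{dim})~\cite{gm}, but we will not need this.

Let $V$ be the dual space of $C$. An element $x\in V$ assigns a bit $x(\ell)$ to each of the $N\approx4^s$ lines, yet it is described by at most $3^s+1$ bits. Each point $P$ defines an element $e_P\in V$ by $e_P(w)=\one[P\in w]$. The group $G=\mathrm{SL}_3(\F_q)$, of order less than $q^8$, permutes the points and the lines. It acts on $V$ by $(gy)(w)=y(g^{-1}w)$.

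Norms and inner products of functions on $V$ or $V^2$ refer to the uniform probability measure, and a \emph{density} is a nonnegative function of mean $1$. The characters of $V$ are $\chi_w(x)=(-1)^{x(w)}$ for $w\in C$. Those of $V^2$ are $\chi_{v,w}(x,y)=\chi_v(x)\chi_w(y)$, and we write $\widehat h(v,w)=\langle h,\chi_{v,w}\rangle$.

Suppose that $(x,y)$ has density $\nu$ on $V^2$. Then $x+gy$ has density $\pi_g\nu$, where $(\pi_g\nu)(z)=\E_y\,\nu(z+gy,y)$. The linear map $\pi_g$ is a contraction in $L^1$, and
\begin{equation}
\pi_g\chi_{v,w}=\one[v=gw]\,\chi_v. \label{pi}
\end{equation}
One might hope that $\pi_g\nu$ is close to $1$ for most $g$ whenever $\nu$ has nearly full entropy. This is false. The whole plane $\Pts$ belongs to $C$, being the sum of the lines through a point, and it is fixed by $G$. The single bit $x(\Pts)+y(\Pts)$ therefore reveals a bit of $x+gy$ for every $g$.

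We repair this by erasing points. For $Z\subseteq\Pts$, let $M_Z$ be the operator that averages a function on $V$ over translations by $\mathrm{span}\{e_P:P\in Z\}$. It is also a contraction in $L^1$, and
\begin{equation}
M_Z\chi_w=\one[w\cap Z=\emptyset]\,\chi_w. \label{erase}
\end{equation}
Thus $M_Z\pi_g\nu$ retains only the values of $x+gy$ on codewords that avoid $Z$. We call a set \emph{$\rho$-random} if it contains each element independently with probability $\rho$. If $Z$ is $\rho$-random and $\rho$ is a small multiple of $1/q$, then most lines avoid $Z$. We will see that so few erasures already make the sum nearly uniform, unless $\nu$ lacks $\Omega(q)$ bits of entropy.

\section{Main Theorem}
\label{sec:main}

We measure the entropy that a density lacks by $\Ent(\nu)=\E[\nu\ln\nu]\ge0$. If $\nu$ is uniform on a set of measure $\theta$, then $\Ent(\nu)=\ln(1/\theta)$. Throughout, an expectation over $g$ is uniform on $G$.

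\begin{theorem}
\label{mainthm}
Let $\nu$ be a density on $V^2$, let $0<\rho\le1$, and let $Z\subseteq\Pts$ be $\rho$-random and independent of $g$. Then
\[
\E_{g,Z}\,\|M_Z\pi_g\nu-1\|_1\le\frac{150}{q}\sqrt{\frac{\Ent(\nu)}{\rho}}\,.
\]
\end{theorem}

\begin{proof}
The plan is to approximate an erased version of $\nu$ by the square of a function whose spectrum consists of light codewords, and then to analyze such squares. For a density $f$ on $V^2$, define
\[
\En(f)=\sum_{v,w\in C}(|v|+|w|)\,\widehat{\sqrt f}(v,w)^2 .
\]
We use three lemmas, which are proved in the Appendix.

\begin{lemma}
\label{smooth}
There is $\rho'\in(0,\rho/2)$ with the following property. If $Z_1,Z_2\subseteq\Pts$ are independent and $\rho'$-random, then $f=(M_{Z_1}\otimes M_{Z_2})\nu$ satisfies $\E_{Z_1,Z_2}\,\En(f)\le2\Ent(\nu)/\rho$.
\end{lemma}

\begin{lemma}
\label{curves}
Let $C_0=\{w\in C:|w|\le q^2/100\}$. There are a finite set $\T$, on which $G$ acts with no element fixed by the whole group, and a map $S$ from $C_0$ to the subsets of $\T$, such that
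\begin{enumerate}
\item[(a)] $S(gw)=gS(w)$ for all $g\in G$;
\item[(b)] $|S(w)|\le 5|w|/(4q)$, and $S(w)=\emptyset$ only for $w=0$;
\item[(c)] $S(w+w')=S(w)\triangle S(w')$ whenever $w$, $w'$ and $w+w'$ lie in $C_0$.
\end{enumerate}
\end{lemma}

\begin{lemma}
\label{mix}
Let $h:V^2\to\R$ satisfy $\|h\|_2\le1$, and suppose that $\widehat h(v,w)=0$ unless $|v|,|w|\le q^2/200$. Put $\kappa=\sum_{v,w}|S(v)|\,\widehat h(v,w)^2$. Then
\[
\E_g\,\big\|\pi_g(h^2)-\|h\|_2^2\big\|_1\le48\sqrt{\kappa/q}\,.
\]
\end{lemma}

To combine them, take $f$ from Lemma~\ref{smooth} and fix $Z_1,Z_2$ for the moment. Let $h$ be the part of the Fourier expansion of $\sqrt f$ with $|v|+|w|\le q^2/200$, and put $\eta=\|\sqrt f-h\|_2\le1$. The definition of $\En$ and Lemma~\ref{curves}(b) give
\[
\eta^2\le\frac{200\,\En(f)}{q^2},\qquad \kappa\le\frac{5\,\En(f)}{4q}\,.
\]
We have $\|f-h^2\|_1\le\eta\,\|\sqrt f+h\|_2\le2\eta$ and $1-\|h\|_2^2=\eta^2\le\eta$. Lemma~\ref{mix} now yields
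\[
\E_g\|\pi_gf-1\|_1\le3\eta+48\sqrt{\kappa/q}\le\frac{100}{q}\sqrt{\En(f)}\,.
\]
By Jensen's inequality and Lemma~\ref{smooth}, the mean of the right side over $Z_1,Z_2$ is at most $(150/q)\sqrt{\Ent(\nu)/\rho}$.

Finally, (\ref{pi}) and (\ref{erase}) show that $\pi_gf=M_{Z'}\pi_g\nu$ with $Z'=Z_1\cup gZ_2$. For each $g$ the set $Z'$ is $(2\rho'-\rho'^2)$-random, so we may couple it with $Z$ in such a way that $Z'\subseteq Z$. Then $M_Z\pi_g\nu-1=M_Z(\pi_gf-1)$. Since $M_Z$ is a contraction, the theorem follows.
\end{proof}

\section{Discussion}
\label{sec:disc}

We pause to interpret the parameters. With $\rho$ of order $1/q$, the bound in Theorem~\ref{mainthm} has order $\sqrt{\Ent(\nu)/q}$. The threshold $q\approx\sqrt N$ is the one suggested by the birthday paradox. If we reveal $x$ on $q$ random lines and $y$ on another $q$, then with constant probability we reveal $x+gy$ on some line that avoids $Z$. The same threshold would appear if the $N$ bits $x(\ell)$ were independent. The theorem says that it survives when they are generated by only about $3^s$ bits, and $q=(3^s)^{\log_32}$ is the source of our exponent.

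Lemma~\ref{curves} is what compensates for the dependence among these bits. Codewords of weight up to about $q^{3/2}$ are sums of few lines~\cite{sw14,sw18}. For square $q$ this description stops there, because Hermitian curves are codewords. We need weights up to a constant multiple of $q^2$. The lemma covers this range by taking irreducible curves as the elements of $\T$, and it does not require us to classify the curves that occur. We have not optimized the constants, so the separations below are asymptotic.

Theorem~\ref{mainthm} can also be read as a statement about randomness extraction, in the manner of~\cite{gkkrw}. The seed is $(g,Z)$, and the output is the restriction of $x+gy$ to the codewords that avoid $Z$. For $\rho$ of order $1/q$, this output is nearly uniform to an adversary who stored $o(q)$ classical bits about a uniform pair $(x,y)$. An adversary who stored the state (\ref{state}) below, which has $O(\log q)$ qubits, can learn $(x+gy)(\ell)$ for a random line $\ell$ once $g$ is announced. That line avoids $Z$ with constant probability.

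\section{Quantum and Classical Communication}
\label{sec:comm}

Given a large $n$, choose the largest $s$ with $2(3^s+1)\le n$. Then $q=\Theta(n^{\log_32})$, and by (\ref{dim}) an element of $V^2$ or of $G\times V$ fits in $n$ bits. Both of our functions test the statistic
\[
\bias(z)=\frac1N\sum_{\ell}\chi_\ell(z),\qquad z\in V,
\]
where the sum is over all lines.

We need its behavior under two distributions. First, let $z$ be uniform. Any ten distinct lines are linearly independent, since each has a point on none of the others. The signs $\chi_\ell(z)$ are therefore $10$-wise independent, so $\E\,\bias(z)^{10}=O(N^{-5})$ and
\begin{equation}
\Pr[\bias(z)>0.1]=O(q^{-10}). \label{null}
\end{equation}
Second, let $Z$ be $\rho$-random with $\rho=1/(40q)$, and let $e$ be uniform in $\mathrm{span}\{e_P:P\in Z\}$. With probability $1-o(1)$ we have $|Z|\le q/25$, and then $e(\ell)\ne0$ for at most $|Z|(q+1)\le N/25$ lines. If $e'$ is an independent copy of $e$, it follows that
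\begin{equation}
\bias(e)\ge0.8\quad\text{and}\quad\bias(e+e')\ge0.8\qquad\text{with probability }1-o(1). \label{alt}
\end{equation}
The operator $M=\E_ZM_Z$ is convolution with the law of $e$. By Theorem~\ref{mainthm} and convexity, every density $\nu$ on $V^2$ satisfies
\begin{equation}
\E_g\|M\pi_g\nu-1\|_1\le1000\sqrt{\Ent(\nu)/q}\,. \label{noisy}
\end{equation}

In the first problem Alice holds $(x,y)\in V^2$, Bob holds $(g,z)\in G\times V$, and
\[
f_1=\begin{cases}1&\text{if }\bias(x+gy+z)\ge0.8,\\ 0&\text{if }\bias(x+gy+z)\le0.1.\end{cases}
\]

\begin{theorem}
\label{oneway}
$Q^1(f_1)=O(\log n)$ and $R^1(f_1)=\Theta(n^{\log_32})$.
\end{theorem}

\begin{proof}
For the quantum protocol, Alice sends copies of
\begin{equation}
\psi_{x,y}=\frac1{\sqrt{2N}}\sum_\ell\big(\chi_\ell(x)\,|0,\ell\rangle+\chi_\ell(y)\,|1,\ell\rangle\big). \label{state}
\end{equation}
Let $O_g$ be the involution that exchanges $|0,\ell\rangle$ with $|1,g^{-1}\ell\rangle$ for every $\ell$. It is an observable with eigenvalues $\pm1$, and $\langle\psi_{x,y},O_g\psi_{x,y}\rangle=\bias(x+gy)$. Bob changes signs to obtain $\psi_{x+z,y}$ and measures $O_g$. A constant number of copies suffices, and each has $O(\log n)$ qubits.

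For the classical protocol, the public coins select two independent $(K/q)$-random sets of lines $\Lambda_0,\Lambda_1$, where $K$ is a large constant. Alice sends $x$ on $\Lambda_0$ and $y$ on $\Lambda_1$. The players give up if this would take more than $4Kq$ bits, an event of probability $o(1)$. Bob computes
\[
\frac{q^2}{K^2N}\sum_{\ell\in\Lambda_0\cap g\Lambda_1}\chi_\ell(x+gy+z),
\]
which has mean $\bias(x+gy+z)$ and variance at most $1/K^2$. Hence $R^1(f_1)=O(q)$.

For the lower bound, let $x,y,g$ be independent and uniform. Under $\mu_0$ let $z$ be uniform and independent of them, and under $\mu_1$ let $z=x+gy+e$. By (\ref{null}) and (\ref{alt}), the acceptance probabilities of a correct protocol under $\mu_1$ and $\mu_0$ differ by at least $1/3-o(1)$. Fix the coins so that this remains true. A message of $c$ bits then partitions $V^2$ into at most $2^c$ sets. Let $i$ be the index of the set containing $(x,y)$, and let $\nu_i$ be the density that is uniform on that set. The mean of $\Ent(\nu_i)$ is the entropy of $i$ in nats, so it is at most $c$.

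The pair $(i,g)$ has the same law under both distributions, with $i$ independent of $g$. Given this pair, $z$ has density $1$ under $\mu_0$ and density $M\pi_g\nu_i$ under $\mu_1$. Bob's output is a function of $(i,g,z)$, so (\ref{noisy}) and Jensen's inequality give
\[
\frac13-o(1)\le\frac12\,\E_{i,g}\|M\pi_g\nu_i-1\|_1\le500\sqrt{c/q}\,.
\]
Thus $c=\Omega(q)$.
\end{proof}

Interaction makes $f_1$ easy, because Bob can announce $g$. Following~\cite{shape}, we now hide $g$ from both players. Alice holds $(x,y)\in V^2$, Bob holds $(x',y')\in V^2$, and
\[
f_2=\begin{cases}1&\text{if }\max_{g}\bias\big(x+x'+g(y+y')\big)\ge0.8,\\ 0&\text{if }\max_{g}\bias\big(x+x'+g(y+y')\big)\le0.1.\end{cases}
\]

\begin{theorem}
\label{twoway}
$Q^1(f_2)=O(\log^2n)$ and $R(f_2)=\Omega(n^{\log_32})$. The function $f_2$ can also be computed by a referee who receives simultaneous messages of $O(\log^2n)$ qubits from players who share entanglement.
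\end{theorem}

\begin{proof}
Alice sends $k$ copies of (\ref{state}), and Bob changes signs to obtain $\Psi=\psi_{x+x',y+y'}^{\otimes k}$. In the simultaneous model the players start from $k$ maximally entangled states of local dimension $2N$, apply their own signs, and send their halves. The referee then holds an isometric image of $\Psi$.

We test all $g$ at once, using the spectral argument behind the quantum OR lemma of~\cite{hlm}. Let $P_g$ project onto the eigenspaces where the average of $O_g$ over the $k$ copies exceeds $1/2$. Put $\varepsilon=1/(1000|G|)$. By Hoeffding's inequality, some $k=O(\log n)$ ensures that $\|P_g\Psi\|^2\le\varepsilon$ when the bias belonging to $g$ is at most $0.1$, and that $\|\Psi-P_g\Psi\|^2\le\varepsilon$ when it is at least $0.8$. Let $W$ project onto the eigenspaces of $\sum_gP_g$ with eigenvalue below $1/100$. We measure $\{W,I-W\}$ and reject on outcome $W$. If $f_2=0$, Markov's inequality bounds the acceptance probability by $100|G|\varepsilon=0.1$. If $f_2=1$, take a maximizing $g$. Since $WP_gW\preceq I/100$, we have
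\[
\|W\Psi\|\le\|WP_g\Psi\|+\|\Psi-P_g\Psi\|\le0.1+\sqrt\varepsilon ,
\]
so the rejection probability is below $1/3$.

For the lower bound, let $\mu_0$ be uniform on $V^4$. To sample from $\mu_1$, draw $g,e,e'$ independently and choose the input uniformly subject to $x+x'+g(y+y')=e+e'$. By (\ref{null}) and a union bound over $G$, we have $f_2=0$ with $\mu_0$-probability $1-o(1)$. By (\ref{alt}), we have $f_2=1$ with $\mu_1$-probability $1-o(1)$.

Put $\delta=20000^{-2}$. Let $A,B\subseteq V^2$ both have measure at least $\exp(-\delta q)$, and let $\nu_A,\nu_B$ be the uniform densities on them. The constraint defining $\mu_1$ says that $x+gy+e=x'+gy'+e'$, so
\[
\mu_1(A\times B)=\mu_0(A\times B)\;\E_g\langle M\pi_g\nu_A,M\pi_g\nu_B\rangle .
\]
Any two densities $p,p'$ satisfy
\[
\langle p,p'\rangle\ge\big(\E\min(p,p')\big)^2=\big(1-\tfrac12\|p-p'\|_1\big)^2\ge1-\|p-1\|_1-\|p'-1\|_1 .
\]
Together with (\ref{noisy}), this gives $\mu_1(A\times B)\ge0.9\,\mu_0(A\times B)$.

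With its coins fixed, a protocol of cost $c$ rejects on a disjoint union of at most $2^{c+1}$ rectangles. A rectangle with a side of measure below $\exp(-\delta q)$ has $\mu_0$-measure below $\exp(-\delta q)$. Therefore
\[
\mu_1(\text{reject})\ge0.9\big(\mu_0(\text{reject})-2^{c+1}\exp(-\delta q)\big),
\]
and the same holds after averaging over the coins. Correctness requires $\mu_1(\text{reject})\le1/3+o(1)$ and $\mu_0(\text{reject})\ge2/3-o(1)$. Hence $c=\Omega(q)$.
\end{proof}

\section{Conclusion}

A single message of $O(\log n)$ qubits can do the work of order $n^{\log_32}$ classical bits in computing a partial Boolean function. The square root attained by Hidden Matching is therefore not the limit of one-way quantum advantage. With $O(\log^2n)$ qubits, the same advantage holds against interactive protocols.

Our exponent is exact for $f_1$, but we do not know whether other functions reach exponents close to $1$. We also leave open whether a total function can exceed the square root with one short quantum message. Lemmas~\ref{smooth} and~\ref{mix} use little about the plane, so another symmetric code with a decomposition like that of Lemma~\ref{curves} might give a larger exponent.

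\appendices

\section{Useful Facts}

The proofs of the lemmas draw on two standard results and on three facts about polynomials.

\begin{theorem}[Margulis--Russo Formula \cite{odonnell}]
\label{russo}
Let $\Phi$ be a real function on the subsets of a finite set, and let $I$ be an $r$-random subset. Then
\[
\frac{d}{dr}\,\E\,\Phi(I)=\sum_i\E\big[\Phi(I\cup\{i\})-\Phi(I\setminus\{i\})\big].
\]
\end{theorem}

\begin{theorem}[Quasirandomness \cite{ls,gowers}]
\label{quasi}
Every nontrivial irreducible complex representation of $G$ has dimension at least $q^2-1$. In a finite-dimensional unitary representation of $G$ with no nonzero invariant vector, any two vectors $a,b$ satisfy
\[
\E_g|\langle a,gb\rangle|^2\le\frac{|a|^2|b|^2}{q^2-1}\,.
\]
\end{theorem}

We recall the reason. The matrices that differ from the identity only in the top two entries of the last column form a subgroup $\F_q^2$ whose conjugates generate $G$. A nontrivial representation must contain a nontrivial character of this subgroup. It then contains all $q^2-1$ of them, because $\mathrm{SL}_2(\F_q)$ permutes them transitively. The inequality is Schur orthogonality on each irreducible summand, followed by the triangle and Cauchy--Schwarz inequalities.

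The facts about polynomials are as follows. A \emph{form} is a nonzero homogeneous polynomial in three variables over $\F_q$.
\begin{enumerate}
\item[(F1)] A form of degree $k<q$ is nonzero at some point of $\Pts$. It has at most $k$ zeros on each line through that point, and hence at most $k(q+1)$ zeros in $\Pts$.
\item[(F2)] Coprime forms of degrees $k$ and $m$ have at most $km$ common zeros in $\Pts$. This is B\'ezout's theorem.
\item[(F3)] If a square matrix $H$ over $\F_q[X]$ has nonzero determinant, then $\sum_{a\in\F_q}\operatorname{corank}H(a)\le\deg\det H$. Indeed, if $H(a)$ has corank $r$, then constant row operations make $r$ rows divisible by $X-a$.
\end{enumerate}

\section{Proofs of the Supporting Lemmas}

We prove the lemmas in the order in which they were stated.

\begin{proof}[Proof of Lemma~\ref{smooth}]
We differentiate entropy with respect to the erasure probability, as in the area theorem of coding theory~\cite{akt}. Consider the $2N$ translations of $V^2$ by $(e_P,0)$ and $(0,e_P)$, and index them by $i$. For a set $I$ of indices, let $\nu_I$ be the average of $\nu$ over the group that they generate. An $r$-random set $I$ is the same thing as a pair of independent $r$-random sets $Z_1,Z_2$, and $\nu_I=(M_{Z_1}\otimes M_{Z_2})\nu$.

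Let $\varphi(r)=\E\Ent(\nu_I)$. This is a polynomial in $r$, it is nonnegative on $[0,1]$, and $\varphi(0)=\Ent(\nu)$. By the mean value theorem, $-\varphi'(\rho')\le2\Ent(\nu)/\rho$ for some $\rho'\in(0,\rho/2)$. Averaging cannot increase $\Ent$, so Theorem~\ref{russo} gives, for $\rho'$-random $I$,
\[
-\varphi'(\rho')\ge\E\sum_i\big[\Ent(\nu_I)-\Ent(\nu_{I\cup\{i\}})\big].
\]

Fix $I$ and $i$, and write $f=\nu_I$ and $\bar f=\nu_{I\cup\{i\}}$. Since $\bar f$ is the average of $f$ over the $i$th translation, $\E[f\ln\bar f]=\E[\bar f\ln\bar f]$. The inequality $\ln t\le t-1$, applied with $t=\sqrt{\bar f/f}$, gives
\[
\Ent(f)-\Ent(\bar f)=\E\big[f\ln(f/\bar f)\big]\ge2-2\,\E\sqrt{f\bar f}=\big\|\sqrt f-\sqrt{\bar f}\big\|_2^2 .
\]
The function $\sqrt{\bar f}$ is invariant under the $i$th translation. The last quantity is therefore at least the sum of $\widehat{\sqrt f}(v,w)^2$ over the characters that change sign under this translation. The character $\chi_{v,w}$ changes sign for exactly $|v|+|w|$ indices. Summing over $i$ gives $-\varphi'(\rho')\ge\E\,\En(\nu_I)$.
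\end{proof}

\begin{proof}[Proof of Lemma~\ref{curves}]
We show that a light codeword is, apart from few points, a union of irreducible curves. Associating a curve with such a set goes back to Segre~\cite{segre}, and our use of determinants follows Sz\H{o}nyi and Weiner~\cite{sw14,sw18}. By a \emph{curve} $\Gamma$ we mean a form that is irreducible over $\F_q$, taken up to a scalar. We write $w\cap\Gamma$ for the set of points of $w$ at which it vanishes.

Fix a nonzero $w\in C_0$. In any system of projective coordinates, write the affine points as $(a,b)\in\F_q^2$, and call $w_a=\{b:(a,b)\in w\}$ a \emph{column}. On the affine plane the indicator of a line is a polynomial of total degree at most $q-1$. The same is thus true of the indicator of $w$. For $0\le j\le q-2$, let $p_j\in\F_q[X]$ be the coefficient of $Y^{q-1-j}$ in this polynomial. For $0\le i\le2q-3$, the sum $\sum_{b\in\F_q}b^i$ is $1$ if $i=q-1$ and $0$ otherwise, where $0^0=1$. Hence
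\begin{equation}
\deg p_j\le j,\qquad p_j(a)=\sum_{b\in w_a}b^j\quad(a\in\F_q). \label{power}
\end{equation}
It follows that $p_{2j}=p_j^2$ when $2j\le q-2$, since the two sides agree on $\F_q$ and have degree less than $q$.

\emph{Step 1: $w$ lies in the zero set of a form of low degree.} Put $d=\lceil2|w|/q\rceil$, so that $4d\le0.08q+4$. Suppose that some column has size $k$ with $1\le k\le q/2$, and consider the matrix $H=(p_{i+j})_{0\le i,j<k}$. By (\ref{power}), $H(a)$ is the product of the $k\times|w_a|$ Vandermonde matrix $(b^i)$ with its transpose. So $H(a)$ has rank at most $|w_a|$ for every $a$, and it is nonsingular at the chosen column. Since $\deg\det H\le k(k-1)$, fact (F3) gives
\[
kq-|w|\le\sum_a(k-|w_a|)\le k(k-1)\le kq/2 ,
\]
and hence $k\le d$. Every column therefore has either at most $d$ points or more than $q/2$ points. At most $d$ columns are of the second kind.

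Next we find a nonzero $U=\sum_iU_i(X)Y^i$ of total degree at most $3d$ such that $\sum_iU_ip_{i+j}=0$ for $0\le j<d$. Each left side has degree less than $4d$. These conditions thus amount to at most $4d^2$ homogeneous linear equations in $(3d+1)(3d+2)/2>4d^2$ unknowns, and a solution exists. By (\ref{power}),
\[
\sum_{b\in w_a}U(a,b)\,b^j=0\qquad(a\in\F_q,\ 0\le j<d).
\]
Vandermonde's determinant shows that $U$ vanishes on each column with at most $d$ points. Multiply $U$ by the vertical lines that carry the other columns, homogenize, and multiply by the line at infinity. We obtain a form that vanishes on $w$ and has degree
\[
D\le4d+1\le q/10-1 .
\]

\emph{Step 2: the columns are the roots of one polynomial.} By (F1), we can change coordinates so that this form is nonzero at the common point of the vertical lines. From now on $w_a$ and $p_j$ refer to the new coordinates. The set $w$ has at most $D$ points at infinity. After scaling, the affine version $Q=\sum_iQ_i(X)Y^i$ of the form is monic in $Y$, and its degree in $Y$ equals its total degree $D$.

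For $0\le j\le q-2-D$, the polynomial $\sum_iQ_ip_{i+j}$ has degree less than $q$. It vanishes on $\F_q$ by (\ref{power}), so it is zero. We now work with Laurent series in $1/Y$ over $\F_q(X)$, and we write $O(Y^{t})$ for a series with no exponent above $t$. Put
\[
\Sigma=\sum_{j=0}^{q-2}p_jY^{-j-1}.
\]
The relations just obtained say that $Q\Sigma$ is a polynomial in $Y$ plus $O(Y^{D-q})$. Thus $\Sigma=B/F+O(Y^{-q})$, where $B,F\in\F_q(X)[Y]$ are coprime, $F$ is a monic divisor of $Q$, and $\deg_YB<m:=\deg_YF\le D$. By Gauss's lemma, every monic divisor of $Q$ lies in $\F_q[X,Y]$. Its total degree equals its degree in $Y$, because both degrees are additive and they agree for $Q$.

Let a prime denote $\partial/\partial Y$. In characteristic $2$, the identities $p_{2j}=p_j^2$ give $\Sigma'=\Sigma^2+O(Y^{-q})$. Substituting $B/F$ and multiplying by $F^2$, we get
\[
B'F+BF'+B^2=O(Y^{2m-q}).
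\]
The left side is a polynomial in $Y$ and $2m<q$, so it is zero. Then $F$ divides $B(B+F')$, and hence it divides $B+F'$. Comparing degrees gives $B=F'$. We have shown that
\begin{equation}
\gcd(F,F')=1,\qquad F'/F=\Sigma+O(Y^{-q}). \label{logder}
\end{equation}

Since $F$ is monic, we may substitute $X=a\in\F_q$ in the expansion of $F'/F$. The coefficient of $Y^{-j-1}$ becomes the sum of the $j$th powers of the roots of $F(a,Y)$, taken in an algebraic closure and with multiplicity. By (\ref{power}) and (\ref{logder}), the set of roots of odd multiplicity has the same power sums as $w_a$ for $0\le j\le q-2$. Both sets lie among the at most $D$ roots of $Q(a,Y)$. Another use of Vandermonde's determinant gives
\begin{equation}
w_a=\{\text{roots of }F(a,Y)\text{ of odd multiplicity}\}\qquad(a\in\F_q). \label{roots}
\end{equation}

We note that $F\ne1$. Otherwise $w$ would be a nonempty proper subset of the line at infinity, so one line would meet $w$ once and another would miss it. But any two lines, equal or not, share an odd number of points. All lines therefore meet a given codeword with the same parity.

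\emph{Step 3: each curve is nearly full or nearly empty.} By (\ref{logder}), $F$ is a product of distinct monic irreducible factors. We call their homogenizations the \emph{components} of $w$. Let $\Gamma$ be one of these factors, of degree $k$. Let $w_\Gamma$ consist of the pairs $(a,b)$ with $a\in\F_q$ for which $b$ is a root of $\Gamma(a,Y)$ and a simple root of $F(a,Y)$. By (\ref{roots}), $w_\Gamma\subseteq w\cap\Gamma$. These sets are disjoint for different components.

Consider the matrix of multiplication by $F'$ on $\F_q[X][Y]/(\Gamma)$, in the basis $1,Y,\dots,Y^{k-1}$. Reduction modulo $\Gamma$ does not increase total degree, so the $(i,j)$ entry has degree at most $m-1+j-i$. The determinant thus has degree at most $kD$, and it is nonzero by (\ref{logder}). The corank at $X=a$ is $\delta_a=\deg\gcd(\Gamma(a,Y),F'(a,Y))$. By (F3), $\sum_a\delta_a\le kD$.

Suppose that a root of $\Gamma(a,Y)$ has multiplicity $\mu$ and is a multiple root of $F(a,Y)$. Then it contributes at least $\max(1,\mu-1)\ge\mu/2$ to $\delta_a$. Consequently
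\begin{equation}
|w\cap\Gamma|\ge|w_\Gamma|\ge\sum_a(k-2\delta_a)\ge k(q-2D)\ge0.8\,kq. \label{full}
\end{equation}

Now let $\Gamma$ be a curve of degree $k$ that is not a component. If it is the line at infinity, it contains at most $D$ points of $w$. Otherwise it has at most $k$ points at infinity, and by (\ref{roots}) and (F2) it contains at most $kD$ affine points of $w$. In both cases
\begin{equation}
|w\cap\Gamma|\le k(D+1)\le0.1\,kq. \label{empty}
\end{equation}

\emph{Step 4: the map $S$.} Let $\T$ be the set of curves of degree at most $q/10$ that vanish at some point of $\Pts$. By (F1), the zero set of such a curve is a nonempty proper subset of $\Pts$. Since $G$ is transitive on $\Pts$, no element of $\T$ is fixed by all of $G$. For $w\in C_0$ define
\[
S(w)=\{\Gamma\in\T:|w\cap\Gamma|>(q/2)\deg\Gamma\}.
\]
This definition does not involve coordinates, which gives (a). We have $S(0)=\emptyset$. For $w\ne0$, (\ref{full}) and (\ref{empty}) show that $S(w)$ is the set of components. It is nonempty because $F\ne1$, and the disjoint sets $w_\Gamma$ give $0.8\,q\,|S(w)|\le|w|$. This is (b).

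For (c), fix $\Gamma\in\T$ of degree $k$. Each point lies in none or exactly two of $w$, $w'$ and $w+w'$. The sizes of their three intersections with $\Gamma$ therefore satisfy the triangle inequalities, and by (F1) their sum is at most $2k(q+1)<2.4\,kq$. Each size is at most $0.1\,kq$ or at least $0.8\,kq$. The triangle inequalities rule out exactly one large size, and the bound on the sum rules out three. So $\Gamma$ lies in an even number of the sets $S(w)$, $S(w')$ and $S(w+w')$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{mix}]
We first put Theorem~\ref{quasi} in a convenient form. The group $G$ permutes the coordinates of the Euclidean space $\R^{\T}$. Let $\Pi$ be the orthogonal projection onto the invariant vectors, and define a Hilbert norm by
\[
|a|_*^2=|\Pi a|^2+\frac2q\,|a|^2 .
\]
Applying Theorem~\ref{quasi} on the kernel of $\Pi$, and then Cauchy--Schwarz, we get
\begin{equation}
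\big(\E_g\langle a,gb\rangle^2\big)^{1/2}\le|\Pi a|\,|\Pi b|+\frac2q\,|a|\,|b|\le|a|_*|b|_* . \label{star}
\end{equation}
Every orbit $O\subseteq\T$ has more than one element. The vectors on $O$ with sum zero then form a nonzero representation without invariant vectors, so $|O|\ge q^2$. For $A\subseteq\T$ with $|A|\le q$, it follows that
\begin{equation}
|\one_A|_*^2=\sum_O\frac{|A\cap O|^2}{|O|}+\frac{2|A|}q\le\frac{3|A|}q\le3 . \label{indicator}
\end{equation}
By Lemma~\ref{curves}(b), this applies to every subset of every $S(w)$.

Now fix $J\subseteq\T$. Define a linear operator by $L_J\chi_u=|S(u)\cap J|\,\chi_u$ for $u\in C_0$. It can be applied to $\pi_g(h^2)$, whose spectrum lies in $C_0$. Write
\[
A_v=S(v)\cap J,\qquad B_w=gS(w),\qquad\kappa_J=\sum_{v,w}|A_v|\,\widehat h(v,w)^2 .
\]
We claim that
\begin{equation}
\E_g\|L_J\pi_g(h^2)\|_1\le24\sqrt{\kappa_J/q}\,. \label{claim}
\end{equation}

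Expand $h^2$ as the sum of the terms $\widehat h(v,w)\widehat h(v',w')\chi_{v+v',w+w'}$. By (\ref{pi}), a term survives $\pi_g$ only if $u:=v+v'$ equals $g(w+w')$. In that case parts (a) and (c) of Lemma~\ref{curves} give
\[
S(v)\triangle S(v')=S(u)=B_w\triangle B_{w'} .
\]
If four bits satisfy $\alpha\oplus\alpha'=\beta\oplus\beta'$, then this common value equals $(\alpha+\alpha')(\beta+\beta')-4\alpha\alpha'\beta\beta'$ as an integer. Applying this to each $\Gamma\in J$ and summing, we obtain
\[
|S(u)\cap J|=|A_v\cap B_w|+|A_{v'}\cap B_{w'}|+|A_v\cap B_{w'}|+|A_{v'}\cap B_w|-4\,|A_v\cap B_w\cap A_{v'}\cap B_{w'}| .
\]
Define real functions $h_\Gamma$ and $\R^{\T}$-valued functions $a,b$ on $V^2$ by
\[
h_\Gamma=\sum_{v,w}\one[\Gamma\in A_v\cap B_w]\,\widehat h(v,w)\chi_{v,w},\qquad
a=\sum_{v,w}\one_{A_v}\widehat h(v,w)\chi_{v,w},\qquad
b=\sum_{v,w}\one_{S(w)}\widehat h(v,w)\chi_{v,w}.
\]
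The functions $h_\Gamma$ depend on $g$, while $a$ and $b$ do not. The last identity now reads
\begin{equation}
L_J\pi_g(h^2)=\pi_g\Big(2h\sum_\Gamma h_\Gamma+2\langle a,gb\rangle-4\sum_\Gamma h_\Gamma^2\Big), \label{three}
\end{equation}
where the action of $g$ and the inner product are taken in $\R^{\T}$ at each point of $V^2$.

We bound the three terms separately. By (\ref{star}) and (\ref{indicator}), $\E_g|A_v\cap B_w|^2\le9|A_v|/q$. Hence
\[
\tau^2:=\E_g\sum_{v,w}|A_v\cap B_w|^2\,\widehat h(v,w)^2\le9\kappa_J/q .
\]
Parseval's identity, Cauchy--Schwarz and $\|h\|_2\le1$ give
\[
\E_g\Big\|h\sum_\Gamma h_\Gamma\Big\|_1\le\tau,\qquad
\E_g\Big\|\sum_\Gamma h_\Gamma^2\Big\|_1=\E_g\sum_{v,w}|A_v\cap B_w|\,\widehat h(v,w)^2\le\tau .
\]
For the middle term we apply (\ref{star}) at each point of $V^2$. Cauchy--Schwarz, Parseval's identity for the norm $|\cdot|_*$, and (\ref{indicator}) then give
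\[
\E_g\|\langle a,gb\rangle\|_1\le\big(\E|a|_*^2\big)^{1/2}\big(\E|b|_*^2\big)^{1/2}\le\sqrt{3\kappa_J/q}\cdot\sqrt3 .
\]
Each of the three quantities is thus at most $3\sqrt{\kappa_J/q}$. Since $\pi_g$ is a contraction, (\ref{three}) implies (\ref{claim}).

It remains to remove $L_J$. For $0<t<1$, let $J\subseteq\T$ be $t$-random. Let $\sigma_\Gamma=1$ for $\Gamma\in J$, and let the other $\sigma_\Gamma$ be independent uniform signs. Put $\sigma(v)=\prod_{\Gamma\in S(v)}\sigma_\Gamma$ and
\[
h^\sigma=\sum_{v,w}\sigma(v)\,\widehat h(v,w)\,\chi_{v,w}.
\]
The bound (\ref{claim}) holds for $h^\sigma$ with the same $\kappa_J$, and $\E_J\kappa_J=t\kappa$.

By Lemma~\ref{curves}(c), $\sigma(v)\sigma(v')=\sigma(v+v')$ on the spectrum of $h$. So the coefficient of $\chi_u$ in $\pi_g((h^\sigma)^2)$ is $\sigma(u)$ times its coefficient in $\pi_g(h^2)$. Given $J$, the mean of $\sigma(u)$ is $\one[S(u)\subseteq J]$. Using Lemma~\ref{curves}(b), we find
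\[
\int_0^1\E_{J,\sigma}\big[\,|S(u)\cap J|\,\sigma(u)\big]\,\frac{dt}t=\int_0^1|S(u)|\,t^{|S(u)|}\,\frac{dt}t=\one[u\ne0].
\]
The constant coefficient of $\pi_g(h^2)$ is $\|h\|_2^2$. Therefore
\[
\pi_g(h^2)-\|h\|_2^2=\int_0^1\E_{J,\sigma}\,L_J\pi_g\big((h^\sigma)^2\big)\,\frac{dt}t\,.
\]
Take $L^1$ norms and average over $g$. By (\ref{claim}) and Jensen's inequality, the result is at most
\[
\int_0^124\sqrt{t\kappa/q}\;\frac{dt}t=48\sqrt{\kappa/q}\,.\qedhere
\]
\end{proof}

\end{document}
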